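\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sv}{\operatorname{sv}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\fin}{\hfill$\square$\medskip}

\begin{document}

\title{Sparsity of relations between polylogarithms\\ at algebraic points}
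\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X=\PP^1\setminus\{0,1,\infty\}$. Let $\cA$ be the graded Hopf algebra of mixed Tate motives over $\Qb$, and $\cL=\cA_{>0}/\cA_{>0}^2$ its quotient by products. For algebraic numbers $a_i$ we write $I(a_0;a_1,\dots,a_w;a_{w+1})\in\cL_w$ for the motivic iterated integral. The motivic polylogarithm is $\Li_w(x)=-I(0;1,0,\dots,0;x)$. Fix a number field $F$. For $w\ge2$ the space $\mathcal K_w=K_{2w-1}(F)_\QQ$ is a finite-dimensional subspace of $\cL_w$, which contains $\zeta(w)$ when $w$ is odd. Our main result is the following.

\begin{teo}\label{main}
Let $n\ge1$ and $m\ge2$. There is a proper Zariski closed subset $Z\subset X^n$ such that, for all $(x_1,\dots,x_n)\in X^n(\Qb)\setminus Z$ and $2\le w\le m$, the classes $\Li_w(x_1),\dots,\Li_w(x_n)$ are linearly independent over $\QQ$ modulo $\mathcal K_w$.

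More generally, consider a rational linear combination of the multiple polylogarithms $I(0;\epsilon_1,\dots,\epsilon_w;x_i)$ with $\epsilon_j\in\{0,1\}$. If its value at one point of $X^n(\Qb)\setminus Z$ lies in $\mathcal K_w$, then it is constant on $X^n$.
\end{teo}

There is no restriction on the coefficients of a relation, nor on the degree or height of the point. Since $\cA$ is a polynomial algebra, it follows that outside $Z$ these $n(m-1)$ polylogarithms are algebraically independent in $\cA$ over the logarithms of all algebraic numbers. Roots of unity show that the theorem fails in weight one.

Theorem \ref{main} is the motivic form, for polylogarithms of weight at least two, of the non-density predicted by the Zilber--Pink conjecture for variations of mixed Hodge structure \cite{Kl,BKU}. Isolated identities between polylogarithms are classical; see \cite{Za}. The numerical values are known to be independent at points very close to $0$ \cite{DHK}. To pass from our statements to numerical ones, one would need Grothendieck's period conjecture.

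A relation $\sum a_i\Li_2(x_i)=0$ with all $a_i\ne0$ places the point $(x_i,1-x_i)_i$ in a subgroup of codimension $n$ of $\Gm^{2n}$. Such intersections with $X^n$ have the expected dimension and are Zariski dense. They therefore lie outside the scope of the Zilber--Pink conjecture for commutative groups, for which see \cite{BMZ,Mau,BDK,OA}. For $n=1$ they have bounded height, by Bombieri, Masser and Zannier \cite{BMZ}. Habegger \cite{Ha} extended that bound to non-degenerate varieties, but $X^n$ is degenerate for $n\ge2$. For instance, if $x^N+(1-x)^N=1$, then $\Li_2(x^N)-N^2\Li_2(x)$ lies in the Bloch group. Here the height of $x$ stays bounded (see \cite{AMZ}), while the height of $x^N$ and the coefficient are unbounded. Points of this kind are the main difficulty.

\begin{cor}\label{two}
Only finitely many $q\in\QQ$ occur in a relation $\Li_2(x)=q\Li_2(y)\ne0$ with $x,y\in X(\Qb)$.
\end{cor}

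Two of the steps in the proof hold for arbitrary iterated integrals, which span $\cL$ by \cite{KRS}. Let $Y$ be an irreducible variety over $\Qb$. A {\it family} on $Y$ is a finite set of symbols $I(a_0;\dots;a_{w+1})$, whose span is stable under Goncharov's cobracket, and whose arguments are regular functions, any two being equal everywhere or nowhere. One may take all symbols of weight at most $m$ in given functions. A point $P\in Y(\Qb)$ is {\it exceptional in weight $w$} if some rational combination of the symbols of weight $w$, not constant on $Y$, has its value at $P$ in $\mathcal K_w$.

\begin{teo}\label{bounded}
In any family, and for any $w\ge2$, a set of points of bounded height that are exceptional in weight $w$ is not Zariski dense.
\end{teo}

Stratify by coincidences of the arguments and use noetherian induction. It follows that, for given $n$, $w\ge2$ and $T$, only finitely many subspaces of $\QQ^n$ occur as the space of relations between $n$ iterated integrals of weight $w$ with arguments of height at most $T$. This applies to multiple polylogarithms at roots of unity of all orders, and is an analogue of Mann's theorem \cite{Ma}.

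\begin{teo}\label{weights}
In any family there is a dense open subset of $Y$ on which every point that is exceptional in some weight $w\ge2$ is exceptional in weight two.
\end{teo}

We do not remove the height bound from Theorem \ref{bounded} for an arbitrary family. Theorem \ref{weights} reduces that question to weight two. The closed sets in our statements are not effective.

To prove the theorems, we take a generic sequence of exceptional points and pass to a real limit of the relations they satisfy. When the heights are bounded, the points become small for a real divisor. Their conjugates then equidistribute, and a maximum principle gives a contradiction. For Theorem \ref{main} we rescale each coordinate by its own height before taking the limit. We then use the Bloch--Wigner function if a coordinate of bounded height survives in the limit, and the Vojta--R\'emond inequality if none does.

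\section{Preliminaries on motivic polylogarithms and heights}

\subsection{Iterated integrals, periods}

We recall some facts from \cite{DG,Go}. The space $\cL$ is a graded Lie coalgebra, with cobracket $\delta$. One has $\cL_1=\Qb^*\otimes\QQ$, and for $w\ge2$ the kernel of $\delta$ on $\cL_w$ is $K_{2w-1}(\Qb)_\QQ$. Goncharov's formula for $\delta I$ already defines a Lie coalgebra structure on the formal symbols. Write $[ab]$ for the class of $a-b$, with $[aa]=0$. Then $I(a;b;c)=[bc]-[ab]$ and
$$
\delta I(a;b,c;d)=\pm\big(t(a,b,c)-t(b,c,d)\big),
$$
where $t(a,b,c)=[ab]\wedge[bc]+[bc]\wedge[ca]+[ca]\wedge[ab]$. If $a,b,c$ are distinct, $t(a,b,c)=f\wedge(1-f)$ with $f=(a-b)/(a-c)$. Otherwise it is zero.

Each embedding $\iota:\Qb\to\CC$ gives a single-valued period homomorphism $\sv_\iota:\cA\to\CC$; see \cite{Br} and \cite[\S3.2]{CDG}. Its logarithm for the convolution product is a linear form $p_\iota$ on $\cL$. On $\cL_1$ it is $2\log|\iota(\cdot)|$. On $K_{2w-1}$ it is a non-zero multiple of the Borel regulator. So for a number field $K$ and $w\ge2$, the $p_\iota$ are jointly injective on $K_{2w-1}(K)\otimes\RR$ \cite{Bo}.

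The number $\sv_\iota I(a_0;\dots;a_{w+1})$ is a real-analytic function of the $\iota a_j$, as long as the coincidences among them are fixed. Let $\Omega$ be the functional that sends a symbol of weight one to its logarithmic differential, and other symbols and all products to zero. The differential equation of iterated integrals gives $d\sv=\sv*\,\Omega+\overline\Omega*\sv$. For $\ell=\log\sv$ this reads
\begin{equation}\label{ode}
d\ell=\frac{\ad\ell}{1-e^{-\ad\ell}}\,\Omega+\frac{\ad\ell}{e^{\ad\ell}-1}\,\overline\Omega
=\Omega+\overline\Omega+\tfrac12[\ell,\Omega-\overline\Omega]+\cdots,
\end{equation}
where the omitted terms contain $\ad\ell$ at least twice.

\subsection{The Lie algebra of a family}

Take a family on $Y$, defined over a number field $K\supset F$, with weights at most $m$. Let $E$ be the direct sum of the span of its symbols and of $\mathcal K_2,\dots,\mathcal K_m$. Evaluation at $P\in Y(\Qb)$ is a morphism of Lie coalgebras $s_P:E\to\cL$. Thus $\fh_P=(\ker s_P)^\perp$ is a graded Lie subalgebra of $E^*$. Let $C$ be the quotient of $E$ dual to the Lie algebra generated by all the $\fh_P$. Every $s_P$ factors through $C$. Put
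$$
\Gamma=C_1,\qquad \fu=\operatorname{Hom}(C,\RR),\qquad \xi([x,y])=(\delta\xi)(x,y).
$$
These data have the following properties.
\begin{itemize}
\item[(S1)] $\Gamma$ is a subspace of $\cO(Y)^*\otimes\QQ$, on which $s_P$ is evaluation.
\item[(S2)] $\delta C_2$ lies in the span of the $f\wedge(1-f)$ with $f,1-f\in\cO(Y)^*$.
\item[(S3)] For $\sigma:K\to\CC$ there is a real-analytic map $\ell:Y_\sigma(\CC)\to\fu_\CC$ satisfying (\ref{ode}), with $\xi(\ell(\iota P))=p_\iota(s_P\xi)$ for every $\iota$ extending $\sigma$.
\item[(S4)] If $\xi\in C_w\otimes\RR$, $w\ge2$ and $\delta\xi=0$, then $\xi(\ell)$ is constant on each $Y_\sigma(\CC)$. If all these constants vanish, then $\xi=0$.
\end{itemize}
Property (S1) holds because a unit whose values are all roots of unity is constant. In (S3), $\ell$ lies in $\fu_\CC$ at algebraic points, hence everywhere by continuity.

In (S4), constancy follows from (\ref{ode}). For rational $\xi$, Borel's theorem then shows that $s_P\xi$ is a class $c(\xi)$ independent of $P$. If $c(\xi)=0$, then $\xi$ kills all the $\fh_P$ and all brackets, so $\xi=0$. Thus $c$ is injective, and Borel's theorem gives the statement over $\RR$.

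We call $(Y,C,(s_P))$ a {\it system} if it satisfies (S1)--(S4). We freely enlarge $K$ and shrink $Y$, and we assume $Y$ smooth and affine. A graded subcoalgebra of a system is a system. So is the restriction to a subvariety on which $\Gamma$ remains injective. If $s_P$ is injective on $C_w$, then $P$ is not exceptional in weight $w$.

\subsection{Equidistribution and height inequalities}

We write $\Gamma$ additively. For $\chi\in\Gamma_\RR$, define $d\log\chi$, $d\arg\chi$ and $\log|\chi|_v$ by linearity, and put
$$
h_\chi(P)=\sum_v n_v\big|\log|\chi(P)|_v\big|,
$$
where the $n_v$ are the weights of the absolute Weil height. This is a seminorm in $\chi$. Let $h_\Gamma$ be its sum over a basis of $\Gamma$. Let $\Gamma_0\subset\Gamma$ be the space of constants. By the theorems of Kronecker and Dirichlet, $h_\chi$ is a norm on $\Gamma_0\otimes\RR$.

The {\it rank} of a subspace $U\subset\Gamma_\RR$ is the dimension over $\CC(Y)$ of the span of $d\log U$. It does not depend on $\sigma$, by Lemma \ref{ax} below. A sequence is {\it generic} if every proper closed subset contains only finitely many of its terms. Every Zariski dense set of algebraic points contains a generic sequence.

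\begin{teo}[Yuan--Zhang]\label{yz}
Let $d=\dim Y\ge1$, and let $\chi_1,\dots,\chi_d\in\Gamma_\RR$ span a space of rank $d$. Shrink $Y$ so that the $d\log\chi_j$ are everywhere independent.

{\rm(a)} There is $c>0$ such that $h_\Gamma\le c\,(1+\sum_j h_{\chi_j})$ on a dense open subset.

{\rm(b)} Let $(P_k)$ be generic with $\sum_jh_{\chi_j}(P_k)\to0$. For each $\sigma$, the Galois orbits of the $P_k$ equidistribute in $Y_\sigma(\CC)$ for the probability measure proportional to $|d\arg\chi_1\wedge\dots\wedge d\arg\chi_d|$ on $S=\{|\chi_1|=\dots=|\chi_d|=1\}$.
\end{teo}

\pf For rational $\chi_j$, the functions $\sum_j|\log|\chi_j|_v|$ define a nef adelic $\QQ$-divisor, pulled back from $(\PP^1)^d$. When rational $\chi_j$ tend to real ones, these divisors converge in the boundary topology. The limit is a nef adelic line bundle in the sense of \cite{YZ}. Its height is $\sum h_{\chi_j}$, and its measure at $\sigma$ is the one stated.

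Put $\rho=(\log|\chi_j|)_j$ and $\theta=(\arg\chi_j)_j$. In the rational case the geometric degree is a fixed positive multiple of $\int_{\rho\in Q}|d\rho\,d\theta|$, for any unit cube $Q$. By Fatou's lemma the degree of the limit is positive. Now (a) is the height inequality of \cite[Chapter 5]{YZ}. In (b), nefness and the fundamental inequality show that $Y$ has height zero, so the equidistribution theorem of the same chapter applies. \fin

Real limits of multiplicative relations are used for height bounds in \cite{Ha}, and real divisors are used for equidistribution in \cite{DM}.

We also need a special case of R\'emond's inequality \cite{Re}, in Dill's form \cite{Di}.

\begin{teo}[R\'emond, Dill]\label{vojta}
Let $X_1,\dots,X_s$, $s\ge2$, be irreducible closed subvarieties of positive dimension of projective spaces over $\Qb$. Let $e,t,\vartheta$ be positive integers. There is $c>0$ with the following property.

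Let $b_1,\dots,b_s$ be positive integers, and let each of $\varphi_1,\dots,\varphi_e$ be a quotient of two monomials of multidegree $(tb_1,\dots,tb_s)$. Let $\mathcal M$ be the pull-back of $\cO(1,\dots,1)$ from $(\PP^1)^e$ to the closure of the graph of $\varphi$. Let $x\in\prod X_j(\Qb)$ have no zero coordinate. Suppose that $b_j\ge c\,b_{j+1}$ for $j<s$, that all $h(x_j)\ge c$, and that
$$
\mathcal M^{\dim Z}\cdot Z\ge\vartheta^{-1}\prod_jb_j^{\dim Z_j}
$$
for the strict transform of every product $Z=\prod Z_j$ of irreducible subvarieties through $x$. Then $\sum_jb_jh(x_j)\le c\sum_lh(\varphi_l(x))$.
\end{teo}

This is the case of \cite{Di} where the auxiliary very ample bundle is $\mathcal M\otimes\cO(b_1,\dots,b_s)$, with its monomial coordinates.

\section{Degenerate fibres}

Fix a system. Call a subspace $\Gamma'\subset\Gamma$ {\it closed} if it contains every element of $\Gamma$ that is algebraic over $\Qb(\Gamma')$. Let $k'$ be the field of elements of $\Qb(Y)$ algebraic over $\Qb(\Gamma')$. After shrinking, $k'$ defines a smooth morphism $\pi:Y\to Y'$ with geometrically irreducible fibres.

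Put $B=\Gamma'^\perp\subset\fu_1$, and let $\fb$ be the Lie algebra generated by $B$. The space $B$ is spanned by the forms $\ord_\nu$, where $\nu$ runs over the divisorial valuations trivial on $k'$. Along the fibres of $\pi$, the form $\Omega$ takes values in $B_\CC$. The first lemma is a version of Andr\'e's normality theorem \cite{An}.

\begin{lem}\label{ideal}
The subalgebra $\fb$ is an ideal of $\fu$.
\end{lem}

\pf We prove $[\fu_i,\fb_j]\subset\fb_w$ for $i+j=w$, by induction on $w$. For $j\ge2$ this follows from $\fb_j=[B,\fb_{j-1}]$ and the Jacobi identity. For $j=1$, let $\xi\in C_w$ vanish on $\fb_w$, and put $\beta_b=\xi([\,\cdot\,,b])$ for $b\in B$. We must show that $\beta_{\ord_\nu}=0$.

If $w=2$, then $\delta\xi=\sum\gamma_i\wedge\chi_i$ with $\gamma_i\in\Gamma'$. By (S2), its tame symbol at $\nu$ is trivial. Since $k'$ embeds in the residue field of $\nu$, we get $\sum\ord_\nu(\chi_i)\gamma_i=0$, as required.

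Let $w\ge3$. The Jacobi identity and the case $j\ge2$ show that $\beta_b$ kills all brackets. So $\beta_b(\ell)$ is constant. The same case shows that, along a fibre of $\pi$, $\xi$ kills the omitted terms of (\ref{ode}). Hence on a fibre
$$
d\,\xi(\ell)=i\sum_j\beta_{b_j}(\ell)\,d\arg\chi_j,
$$
where $(b_j)$ and $(\chi_j)$ are dual bases of $B$ and $\Gamma/\Gamma'$. Integrate over a small loop around $\nu$ in a general fibre. This gives $\beta_{\ord_\nu}(\ell)=0$ for every $\sigma$, and (S4) concludes. \fin

\begin{lem}\label{base}
The space $C'=\fb^\perp$ is a subcoalgebra with $C'_1=\Gamma'$. The restriction of $s_P$ to $C'$ depends only on $\pi(P)$.
\end{lem}

\pf The first assertion is Lemma \ref{ideal}. By (\ref{ode}), $\xi(\ell)$ is constant on the fibres for $\xi\in C'$. Let $\pi(P)=\pi(P')$. Then $s_P=s_{P'}$ on $\Gamma'$. By induction on the weight, $s_P\xi-s_{P'}\xi$ has zero cobracket and zero regulators, so it vanishes. \fin

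We may therefore {\it pass to the base of $\Gamma'$}. This means replacing $C$ by $C'$, and $Y$ by a subvariety that is dominant and quasi-finite over $Y'$. A generic sequence is replaced, for large $k$, by a generic sequence with the same images in $Y'$. The maps $s_{P_k}$ on $C'$ do not change.

Now let $U\subset\Gamma_\RR$ be any subspace, and fix $\sigma$. Let $\cD$ be the space of derivations of $\CC(Y)/\CC$ annihilated by $d\log U$, and let $k_U$ be their field of constants. The elements of $\Gamma$ that come from $k_U$ form a closed subspace $\Gamma_U$. Take $\Gamma'=\Gamma_U$ above, and put
$$
H=B\cap U^\perp,\qquad \tau=\Omega\big(\operatorname{Der}(\CC(Y)/k_U)\big)\subset B\otimes\CC(Y).
$$
The proof of the next lemma is that of Ax \cite{Ax}.

\begin{lem}\label{ax}
Over $\CC(Y)$ one has $B=\tau+H$. The space $U\cap\Gamma'_\RR$ has rank $\dim Y'$, and $U$ has rank $\dim Y'+\dim U/(U\cap\Gamma'_\RR)$.
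\end{lem}

\pf Let $\chi_1,\dots,\chi_e\in U$ be a basis of $U/(U\cap\Gamma'_\RR)$. Suppose that $\sum f_j\,d\log\chi_j=0$ is a shortest relation in $\Omega^1_{\CC(Y)/k_U}$, with one coefficient equal to $1$. Lie derivatives along $\cD$ show that all $f_j$ lie in $k_U$. Taking residues gives $\sum f_j\ord_\nu\chi_j=0$ for all divisorial $\nu$ trivial on $k_U$. These $\ord_\nu$ span $B$, so all $f_j$ vanish, which is absurd.

Thus $\tau\to B/H$ is onto, and $U$ has rank $\operatorname{trdeg}_\CC k_U+e$. So $U\cap\Gamma'_\RR$ has rank at least $\operatorname{trdeg}_\CC k_U\ge\dim Y'$, and both inequalities must be equalities. \fin

For any closed $\Gamma'$, the last expression in the lemma is an upper bound for the rank. So the rank is the minimum of these bounds, which does not depend on $\sigma$.

\begin{lem}\label{gen}
Let $\fg$ be the Lie algebra generated by $H$. Then $\fg_w=\fb_w$ for all $w\ge2$.
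\end{lem}

\pf By (S2) we have $[\tau,\tau]=0$. We use induction on $w$. Let $\xi\in C_w\otimes\RR$ vanish on $\fg_w$. For $b_i,r\in B$ put
$$
\Phi(b_1,\dots,b_{w-1};r)=\xi(\ad b_1\cdots\ad b_{w-1}\,r),
$$
and let $R$ be the space of $r\in B$ with $\Phi(\,\cdot\,;r)=0$. We extend scalars to $\CC(Y)$.

Let $v\in\Omega(\cD)\subset\tau\cap H$. We claim that $v\in R$. If $w=2$, then $\Phi(b;v)=0$ for $b\in H$ and for $b\in\tau$, and $B=\tau+H$. If $w\ge3$, then by induction $\xi$ kills $[H,\fb_{w-1}]$ and $[\fb_{\ge2},\fb_{\ge2}]$. Exchanging two adjacent $b_i$ changes $\ad b_1\cdots\ad b_{w-1}v$ by an element of $[v,\fb_{w-1}]+[\fb_{\ge2},\fb_{\ge2}]$. So $\Phi(\,\cdot\,;v)$ is symmetric. It vanishes when $b_1\in H$ and when $b_{w-1}\in\tau$, hence identically. This proves the claim.

It follows that $(R\cap H)^\perp\subset\Gamma_\RR$ defines the same space $\cD$ as $U$. Lemma \ref{ax} for this subspace gives $B=\tau+(R\cap H)$. Therefore $[B,B]=[B,R]$, and $\xi$ vanishes on $\fb_w$. \fin

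\section{Generic sequences of bounded height}

Most of this section is devoted to the following statement.

\begin{prop}\label{key}
Let $(P_k)$ be a generic sequence in a system, with $h_\Gamma(P_k)$ bounded. For large $k$, the map $s_{P_k}$ is injective on $C_w$ for all $w\ge2$.
\end{prop}

We begin with a maximum principle.

\begin{lem}\label{max}
Let $Y$ be a smooth affine complex variety of dimension $d\ge1$. Let $\chi_j,\psi_j\in\cO(Y)^*\otimes\RR$ for $1\le j\le d$, with the $d\log\chi_j$ everywhere independent. Let $V$ be a bounded real function with
$$
dV=\sum_j\big(\log|\chi_j|\,d\arg\psi_j-\log|\psi_j|\,d\arg\chi_j\big).
$$
If $V$ vanishes on $S=\{|\chi_1|=\dots=|\chi_d|=1\}$, then $V=0$.
\end{lem}

\pf The functions $\log\chi_j=\rho_j+i\theta_j$ are local coordinates. Let $\mu_r$ be the measure $|d\theta|$ on $\{\rho=r\}$, and put $G(r)=\int V^2d\mu_r$. We must show that $G=0$.

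{\it Cut-offs.} Embed $Y$ as a closed subvariety of $\CC^N$, and put $\Psi=\log(2+|z|^2)$. Consider continuous plurisubharmonic functions $g$ with $|g|\le c\Psi$. Their mixed Monge--Amp\`ere masses are finite, and bounded in terms of $c$ \cite{De}. Let $\Theta$ be a product of $d-1$ currents $dd^cg$ of this kind.

Put $\kappa_R=\kappa(\Psi/R)$, where $\kappa$ is a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Choose a smooth convex $\gamma$ with $\gamma(0)=0$, with $\gamma'\ge1$ bounded, and with $\gamma''\ge1$ on $[1,2]$. The forms $\pm dd^c\kappa_R$ and $d\kappa_R\wedge d^c\kappa_R$ are at most $O(1/R)\,dd^c(R\gamma(\Psi/R))$. Hence
\begin{equation}\label{cut}
\int|dd^c\kappa_R\wedge\Theta|+\int d\kappa_R\wedge d^c\kappa_R\wedge\Theta=O(1/R).
\end{equation}

Up to a constant factor, $\mu_r=(dd^cg_r)^d$ with $g_r=\sum|\rho_j-r_j|$. Since $g_r-g_0$ is bounded, Stokes' formula and (\ref{cut}) show that the mass of $\mu_r$ is independent of $r$. The $\mu_r$ vary continuously against functions with compact support, hence also against bounded continuous functions. So $G$ is bounded and continuous, and $G(0)=0$.

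{\it A differential inequality.} Put
$$
A=\sum\rho_j\frac{\partial}{\partial\rho_j},\qquad A'=\sum\rho_j\frac{\partial}{\partial\theta_j},\qquad u=\sum\rho_j\log|\psi_j|.
$$
The Cauchy--Riemann equations give $AV=-A'u$ and $A'V=Au-2u$. As $[A,A']=A'$, we get $(A^2+A'^2-3A)V=0$. Therefore
$$
(A^2+A'^2-3A)V^2=2(AV)^2+2(A'V)^2.
$$

Multiply by $\phi(\rho)\kappa_R^2$, where $\phi\ge0$ is a test function on $\RR^d$, and integrate by parts against $|d\rho\,d\theta|$. The terms containing both a derivative of $\kappa_R$ and one of $V$ are bounded by
$$
2\phi\kappa_R^2\big((AV)^2+(A'V)^2\big)+2\phi V^2\big((A\kappa_R)^2+(A'\kappa_R)^2\big).
$$
The first part is absorbed by the right-hand side. The other terms with a derivative of $\kappa_R$ are $O(|A\kappa_R|)$.

The region $\rho\in\operatorname{supp}\phi$ has finite volume. On it $A\kappa_R$ and $A'\kappa_R$ tend to $0$ in $L^2$, by (\ref{cut}) with $\Theta=(dd^c\sqrt{1+|\rho|^2})^{d-1}$. In the limit we obtain $(A^2-3A)G\ge0$ as a distribution on $\RR^d$.

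Since $G$ is continuous, this says that $s\mapsto G(s^{1/3}r)$ is convex on $(0,\infty)$ for each $r$. A bounded convex function on a half-line is non-increasing. This one is non-negative and tends to $0$ at $s=0$. So $G=0$. \fin

\noindent{\it Proof of Proposition \ref{key}.} Suppose the contrary. Passing to the base of $\Gamma$, we may assume that the $P_k$ have bounded Weil height. After extracting a subsequence, the spaces $\fh_{P_k}\otimes\RR$ converge to a graded subalgebra $\fh\subset\fu$, with $\fh_w\ne\fu_w$ for some $w\ge2$. Put $U=\fh_1^\perp\subset\Gamma_\RR$. Then:
\begin{itemize}
\item[(i)] $h_\chi(P_k)\to0$ for $\chi\in U$;
\item[(ii)] for $\xi\in\fh^\perp$, $p_\iota(s_{P_k}\xi)\to0$ in probability, the embedding $\iota$ being chosen at random for the Haar measure.
\end{itemize}
Indeed, an element of $\fh^\perp$ is a limit of elements of $\ker s_{P_k}\otimes\RR$. This gives (i), as $h_\Gamma(P_k)$ is bounded. It also gives (ii), since bounded height keeps all but an arbitrarily small proportion of the conjugates in a fixed compact set.

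{\it Step 1: we may assume that $U$ has rank $d=\dim Y$.} Take $\Gamma'=\Gamma_U$. By Lemma \ref{gen}, $\fh$ contains $\fb_{\ge2}$. So the image of $\fh$ in $\fu/\fb$ is still proper in weight $w$. Pass to the base of $\Gamma'$, and replace $\fh$ by this image. Then $U$ is replaced by $U\cap\Gamma'_\RR$, which has full rank by Lemma \ref{ax}. Properties (i) and (ii) persist, and from now on we use only these.

{\it Step 2: $\dim U=d$.} By (i), $U$ contains no non-zero constant. This settles the case $d=0$, in which we put $S=Y_\sigma(\CC)$. For $d\ge1$ we compare two expressions for the limit measure, as Ullmo \cite{Ul} and Zhang \cite{Zh} do.

Choose $\chi_1,\dots,\chi_d\in U$ of rank $d$, and let $S$ be as in Theorem \ref{yz}. For $\chi\in U$ write $d\log\chi=\sum f_j\,d\log\chi_j$. Fix $j$, and a real $t\ne0$ with $1+tf_j\not\equiv0$. Theorem \ref{yz}(b) applies to the $\chi_i$, and also to the tuple in which $\chi_j$ is replaced by $\chi_j+t\chi$. The two limit measures agree on a dense Zariski open set.

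Comparing their supports gives $|\chi|=1$ on $S$, so that $f_j$ is real there. Comparing their densities shows that $|1+tf_j|$ is constant there. Since $S$ is totally real of dimension $d$, the function $f_j$ is a real constant. Thus $\chi-\sum f_j\chi_j$ is a constant in $U$, and so is zero.

{\it Step 3.} We prove the following assertion by induction on $w\ge2$.
\begin{quote}
$(*)$ If $\xi\in C_w\otimes\RR$, $\delta\xi\in U\wedge C_\RR$, and $\xi(\ell)=0$ on $S$ for every $\sigma$, then $\xi=0$.
\end{quote}
By (S4) it suffices to show that $\delta\xi=0$. We may assume $d\ge1$.

Let $w=2$ and $\delta\xi=\sum\chi_j\wedge\psi_j$. By (\ref{ode}), $V=\xi(\ell)/2i$ has the differential of Lemma \ref{max}. It is real because it vanishes on $S$. The Bloch--Wigner function $D$ is bounded and satisfies
\begin{equation}\label{bw}
dD(z)=\log|z|\,d\arg(1-z)-\log|1-z|\,d\arg z.
\end{equation}
So $V$ is bounded, by (S2). Lemma \ref{max} gives $V=0$.

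Write $d\log\psi_j=\sum_lt_{jl}\,d\log\chi_l$. The $(1,0)$-part of $dV=0$ reads
$$
\log|\psi_l|=\sum_jt_{jl}\log|\chi_j|.
$$
Applying $\bar\partial$ gives $\overline{t_{lj}}=t_{jl}$, so the holomorphic matrix $(t_{jl})$ is constant. The displayed equation shows that it is real, hence symmetric. It follows that $\delta\xi=\sum\chi_j\wedge c_j$ with $c_j\in\Gamma_0\otimes\RR$.

Take $\Gamma'=\Gamma_0$. Then $\xi$ kills $[B,B]$, hence also $[B,\fu_1]$ by Lemma \ref{ideal}. The $\chi_j$ are independent modulo constants, so all $c_j$ vanish.

Let $w\ge3$ and $\delta\xi=\sum\chi_j\wedge\beta_j$. At a point of $S$ we have $\chi_j(\ell)=0$, so $\xi([\ell,y])=-\sum\chi_j(y)\beta_j(\ell)$. This vanishes when $y$ is a bracket. At such a point (\ref{ode}) therefore gives
$$
d\,\xi(\ell)=-i\sum_j\beta_j(\ell)\,d\arg\chi_j.
$$
Hence $\beta_j(\ell)=0$ on $S$. The co-Jacobi identity $\sum\chi_j\wedge\delta\beta_j=0$ gives $\delta\beta_j\in U\wedge C_\RR$. By induction all $\beta_j$ vanish. This proves $(*)$.

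Finally, let $w\ge2$ be minimal with $\fh_w\ne\fu_w$, and let $\xi\ne0$ of weight $w$ vanish on $\fh_w$. Since $\fh$ is a subalgebra, $\delta\xi$ lies in $\fh^\perp\wedge C_\RR$, hence in $U\wedge C_\RR$ by minimality. By (ii) and equidistribution, $\xi(\ell)=0$ on $S$. This contradicts $(*)$. \fin

Theorem \ref{bounded} follows at once. Moreover, every variety has a generic sequence of bounded height. So no non-zero element of $C_w$, $w\ge2$, is killed by all the $s_P$. Consequently $P$ is exceptional in weight $w$ if and only if $s_P$ is not injective on $C_w$.

\medskip
\noindent{\it Proof of Theorem \ref{weights}.} Suppose it fails. There are then $w\ge3$ and a generic sequence such that $s_{P_k}$ is injective on $C_2,\dots,C_{w-1}$ and kills some non-zero $\xi_k\in C_w$. Among systems with such a sequence, choose one with $\dim\Gamma$ minimal.

By Proposition \ref{key}, $h_\Gamma(P_k)\to\infty$. We may assume that the seminorms $\chi\mapsto h_\chi(P_k)/h_\Gamma(P_k)$ converge. Let $U\ne\Gamma_\RR$ be the kernel of the limit, and take $\Gamma'=\Gamma_U$. Lemma \ref{ax} and Theorem \ref{yz}(a), applied on $Y'$, show that $\Gamma'\subset U$. This is also clear if $Y'$ is a point. So $\Gamma'\ne\Gamma$.

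By minimality, $\xi_k\notin C'$ for large $k$. After scaling and extracting, the restrictions of the $\xi_k$ to $\fb_w$ converge to a non-zero form $\xi$.

The injectivity in lower weights gives $\delta\xi_k\in W_k\wedge C_{w-1}$, where $W_k=(\Gamma\cap\ker s_{P_k})_\RR$. Let $y\in\fb_{w-1}$. Then $\xi_k([\,\cdot\,,y])$ lies in $W_k$. Since $\fb$ is an ideal, it converges to $\xi([\,\cdot\,,y])$, which therefore lies in $U$. Thus $\xi$ kills $[H,\fb_{w-1}]$. This space is $\fb_w$ by Lemma \ref{gen}, a contradiction. \fin

\section{Proof of Theorem \ref{main}}

It remains to treat the dilogarithm with no bound on the height. Call a subset of $\CC^d$ {\it thin} if it lies in a countable union of locally closed complex analytic sets of dimension less than $d$. The next lemma uses an auxiliary polynomial, in the spirit of Bombieri and Pila \cite{BP}.

\begin{lem}\label{thin}
Let $(P_k)$ be a generic sequence of bounded height in $\Qb^d$, and fix $\sigma:F\to\CC$. Any weak limit $\nu$ of the uniform measures on the conjugates of the $P_k$ above $\sigma$ gives mass zero to thin sets.
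\end{lem}

\pf It suffices to treat the image $\Sigma$ of the closed polydisc of radius $1/3$ under a bounded holomorphic map $f$ from the unit polydisc of $\CC^{d-1}$.

There are at least $\exp(L^{d+1})$ polynomials $Q$ with partial degrees less than $L$ and integer coefficients in $[0,e^L]$. The Taylor coefficients of $Q\circ f$ are at most $e^{O(L)}$. For $T\ge L$, those of order less than $T$ can be located to precision $e^{-T}$ in $\exp O(T^d)$ ways. Take $T=cL^{1+1/d}$, with $c$ small and $L$ large. The box principle gives a non-zero difference $Q$ of two such polynomials with $\log|Q|<-T/2$ on a neighbourhood of $\Sigma$.

For large $k$ we have $Q(P_k)\ne0$. The product formula then gives $\nu(\Sigma)\,T=O(L)$. Let $L\to\infty$. \fin

For a finite set $J$, let $\Log:X(\CC)^J\to(\RR^2)^J$ send $x$ to $(\log|x_i|,\log|1-x_i|)_i$. Let $\omega_i$ be the area form of the $i$-th plane. A {\it coordinate Lagrangian} is a product of coordinate axes, one in each plane. We use the standard fact that every Lagrangian subspace for $\sum c_i\omega_i$, with all $c_i\ne0$, is transverse to some coordinate Lagrangian.

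\begin{lem}\label{level}
Let $J\ne\emptyset$, let $c_i\in\RR^*$, and let $\Pi$ be Lagrangian for $\omega=\sum_Jc_i\omega_i$. Put $V=\sum_Jc_iD(x_i)$. For every $r\in\RR$, the set $\{\Log x\in\Pi,\ V(x)=r\}$ is thin.
\end{lem}

\pf Let $d=|J|$. Let $\chi_1,\dots,\chi_d$ be real monomials in the $x_i$ and $1-x_i$ such that the equations $|\chi_j|=1$ define $\Log^{-1}\Pi$. As the $x_i$ tend to $0$ or $1$, the logarithmic tangent space of $X^J$ tends to any chosen coordinate Lagrangian. So the $\log\chi_j$ are local coordinates outside a hypersurface. There $S=\Log^{-1}\Pi$ is a totally real analytic manifold of dimension $d$.

Suppose that $V$ is constant on a non-empty open subset of $S$. By (\ref{bw}), $dV=\omega(\Log,d\operatorname{Arg})$, where $\operatorname{Arg}$ is the vector of arguments. The map $d\operatorname{Arg}$ sends the tangent space of $S$ onto $(\RR^2)^J/\Pi$. Also $\Log x$ is orthogonal to $\Pi$. Hence $\Log x=0$. This equation has only $2^d$ solutions, a contradiction.

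So $V-r$ extends locally from $S$ to a non-zero holomorphic function, and the lemma follows. \fin

Consider a generic sequence $P_k=(x_{1,k},\dots,x_{n,k})$ in $X^n$. We often omit the index $k$. After extraction, each $h(x_i)$ is bounded or tends to infinity, and the ratios of the unbounded ones converge in $[0,\infty]$. Group the unbounded indices into blocks of comparable height.

Put $N_i=1$ if $h(x_i)$ is bounded. On each block, let $N_i$ be a common power of $2$ comparable to the heights. For each place $v$ set
$$
u_v=\big(N_i^{-1}\log|x_i|_v,\ N_i^{-1}\log|1-x_i|_v\big)_i\in(\RR^2)^n.
$$
Then $\sum_vn_v\|u_v\|$ is bounded independently of $k$.

\begin{lem}\label{scales}
Suppose that all $N_i\to\infty$. Let $\Lambda\subset(\RR^2)^n$ be complementary to a coordinate Lagrangian. Then $\sum_vn_v\operatorname{dist}(u_v,\Lambda)$ does not tend to $0$.
\end{lem}

\pf Let $\lambda:(\RR^2)^n\to\RR^n$ be linear with kernel $\Lambda$. Let $\chi$ be a rational linear map in a small neighbourhood of $\lambda$, and $q$ a denominator for it. Then $q\chi$ defines a monomial map $\varphi:X^n\to\Gm^n$. On the closure of its graph in $(\PP^1)^n\times(\PP^1)^n$, let $L$ and $qM$ be the pull-backs of $\cO(1,\dots,1)$ from the source and from the target. Both are nef, and $tL-M$ is $\QQ$-effective for some $t$ independent of $\chi$.

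We use the formula of Sturmfels and Tevelev \cite{ST}. The degree of a monomial map from an $e$-dimensional subvariety of a torus to $\Gm^e$ is a sum over the maximal tropical cones whose image contains a given general point. Each term is the weight of the cone times the absolute determinant of the map on its lattice.

Every coordinate Lagrangian is spanned by a cone of $X^n$. So $M^n$ is bounded below by a positive number independent of $\chi$. Also $M^{n-1}L\le t^{n-1}L^n$. By Siu's inequality there is a rational $\epsilon\in(0,1)$, independent of $\chi$, such that $M-\epsilon L$ is $\QQ$-linearly equivalent to an effective divisor $\Delta$. Thus
\begin{equation}\label{deg}
M^{\dim Z}\cdot Z\ge\epsilon^n
\end{equation}
for every irreducible $Z\subset X^n$ not contained in $\Delta$. For fixed $\chi$ and large $k$, the point $P_k$ is not in $\Delta$.

We claim that there is $c$, independent of $\chi$, such that for large $k$
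\begin{equation}\label{ineq}
\sum_i\frac{h(x_i)}{N_i}\le c\sum_vn_v\|\chi(u_v)\|.
\end{equation}
If there is only one block, this follows from $h_M\ge\epsilon h_L-O_\chi(1)$ outside $\Delta$.

Otherwise let $N^{(1)}<\dots<N^{(s)}$ be the values of $N_i$ on the blocks, and put $b_j=qN^{(s)}/N^{(j)}$. Let $X_j$ be the product of the lines $\PP^1$ of the $j$-th block, embedded by the Segre product of the maps $(1:x_i:1-x_i)$. In $\varphi$, multiply the exponents of the $j$-th block by $b_j/q$. The new map is of the type considered in Theorem \ref{vojta}, with a parameter $t$ independent of $\chi$ and $k$.

The tropical cones of a product $Z=\prod Z_j$ are products of cones. The rescaling preserves each of them, and multiplies each determinant by $\prod(b_j/q)^{\dim Z_j}$. For $Z$ containing $P_k$, the degree formula and (\ref{deg}) therefore give
$$
\mathcal M^{\dim Z}\cdot Z=(M^{\dim Z}\cdot Z)\prod_jb_j^{\dim Z_j}\ge\epsilon^n\prod_jb_j^{\dim Z_j}.
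$$
Homogeneity of this kind is also used by Maurin \cite{Mau}. The ratios $b_j/b_{j+1}$ and the heights tend to infinity, so Theorem \ref{vojta} applies. Dividing its conclusion by $qN^{(s)}$ gives (\ref{ineq}).

The left side of (\ref{ineq}) is bounded away from $0$. The right side is
$$
O\Big(\sum_vn_v\operatorname{dist}(u_v,\Lambda)+\|\chi-\lambda\|\Big).
$$
It remains to choose $\chi$ close enough to $\lambda$. \fin

\begin{prop}\label{dilog}
The points of $X^n(\Qb)$ at which $\Li_2(x_1),\dots,\Li_2(x_n)$ are linearly dependent modulo $\mathcal K_2$ are not Zariski dense.
\end{prop}

\pf Otherwise take a generic sequence with non-trivial relations $\sum a_i\Li_2(x_i)\in\mathcal K_2$, where the $a_i$ depend on $k$. Define $N_i$ and $u_v$ as above. Scale so that $\max|a_i|N_i^2=1$, and extract so that $a_iN_i^2\to c_i$. Let $I=\{i:c_i\ne0\}$, which is not empty.

Applying $\delta$ gives $\sum a_i\,x_i\wedge(1-x_i)=0$. So the span of the $u_v$ is isotropic for $\sum a_iN_i^2\omega_i$. We may assume that these spans converge. The projection of the limit to $(\RR^2)^I$ lies in a subspace $\Lambda$ that is Lagrangian for $\sum_Ic_i\omega_i$. Writing $u_{v,I}$ for the projection of $u_v$, we have for all $v$
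\begin{equation}\label{near}
\operatorname{dist}(u_{v,I},\Lambda)\le\epsilon_k\|u_v\|,\qquad\epsilon_k\to0.
\end{equation}

Let $J$ be the set of $i\in I$ with $h(x_i)$ bounded. If $J$ is empty, (\ref{near}) contradicts Lemma \ref{scales} for the generic sequence $(x_i)_{i\in I}$.

Suppose that $J$ is not empty. Fix $\sigma:F\to\CC$, and consider the distribution of $((\iota x_i)_{i\in J},u_\iota)$ over the embeddings $\iota$ above $\sigma$. These distributions are tight, because $\sum n_v\|u_v\|$ is bounded. Take a weak limit, and let $(x,u)$ be a point of its support.

By (\ref{near}), $u_I\in\Lambda$. The set $\Log X(\CC)$ lies within bounded distance of the union of the two axes and the diagonal. So for $i\in I\setminus J$, the vector $u_i$ lies on one of these three lines. For each choice of lines $l_i$, the projection of $\Lambda\cap((\RR^2)^J\times\prod l_i)$ to $(\RR^2)^J$ is isotropic for $\sum_Jc_i\omega_i$. Hence $\Log x=u_J$ lies in one of finitely many Lagrangian subspaces.

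The regulator $\sum a_iD(\iota x_i)$ depends only on $\sigma$, since the relation has its value in $K_3(F)\otimes\RR$. It is bounded, so we may assume that it tends to some $r$. We have $a_i\to c_i$ for $i\in J$, and $a_i\to0$ for all other $i$. Therefore $\sum_Jc_iD(x_i)=r$.

By Lemma \ref{level}, the limit distribution of $(x_i)_{i\in J}$ is a probability measure carried by a thin set. This contradicts Lemma \ref{thin}. \fin

\noindent{\it Proof of Theorem \ref{main}.} On the open subset of $X^n$ where the $x_i$ are distinct, take the family of all $I(a;\epsilon_1,\dots,\epsilon_w;b)$ with $w\le m$, $\epsilon_j\in\{0,1\}$, and $a,b\in\{0,1,x_i\}$ for some $i$.

A symbol of weight two has the same cobracket as a rational multiple of $\Li_2(x_i)$. The difference is constant by (S4) and Borel's theorem. Evaluating at a rational point shows that it lies in $K_3(\QQ)_\QQ=0$. So by Proposition \ref{dilog}, the points exceptional in weight two are not dense. By Theorem \ref{weights}, the same holds in all weights $2\le w\le m$. This is the second assertion.

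For the first, it remains to see that a non-trivial combination $\sum a_i\Li_w(x_i)$ cannot be a constant in $\mathcal K_w$. We have $\delta\Li_w(x)=\pm\Li_{w-1}(x)\wedge x$. Take a point where the $x_i$ and $1-x_i$ are multiplicatively independent. By induction on $w$, the $\delta\Li_w(x_i)$ are linearly independent there. \fin

\noindent{\it Proof of Corollary \ref{two}.} Suppose that $\Li_2(x_k)=q_k\Li_2(y_k)\ne0$ with distinct $q_k$. By Theorem \ref{main}, we may assume that the points $P_k=(x_k,y_k)$ lie on one irreducible curve $Y$. Take the system on $Y$ given by all symbols of weight at most two in $0,1,x,y$.

The elements $\Li_2(x)$ and $\Li_2(y)$ span a plane $W\subset C_2$, since the $q_k$ are distinct. Each $s_{P_k}$ has rank one on $W$. By Proposition \ref{key}, the height of $P_k$ tends to infinity.

By Theorem \ref{yz}(a), any limit of the spaces $(\Gamma\cap\ker s_{P_k})_\RR$ consists of constants. Take $\Gamma'=\Gamma_0$. A limit of the lines $W\cap\ker s_{P_k}$ then has cobracket in $\Gamma_{0,\RR}\wedge\Gamma_\RR$, so it kills $\fb_2$. Thus $W$ contains a non-zero element of $C'$. By Lemma \ref{base} its value is a constant $c$. We have $c\ne0$, by the remark following the proof of Proposition \ref{key}.

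Hence $\Li_2(x_k)$ and $\Li_2(y_k)$ are non-zero rational multiples of $c$. If $\delta c=0$, then $x_k$ and $1-x_k$ are multiplicatively dependent, so $x_k$ has bounded height \cite{BMZ}. If $\delta c\ne0$, they lie in a fixed group of rank two, so $x_k$ takes finitely many values \cite{Li}. The same holds for $y_k$. This contradicts the growth of the height. \fin

\end{document}
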